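\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\hF}{\widehat{\mathcal F}}
\newcommand{\hG}{\widehat{\mathcal G}}
\newcommand{\ta}{{}^{\tau}}
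\newcommand{\ud}{\underline d}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\hgt}{\mathrm{ht}}
\DeclareMathOperator{\rk}{rk}

\title{The tautological Chow ring of moduli of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the tautological ring of the moduli stack of $\GL_n$-shtukas with fixed legs, in rational Chow groups and in $\ell$-adic cohomology. It is the cohomology ring of a product of Grassmannians modulo the unstable Schubert classes. On the Langlands dual side, the surviving weights are those in a translate of the negative root cone. This is a function field counterpart of van der Geer's theorem on $\mathcal A_g$. For every reductive group over the field of constants, we also prove the shtuka analogue of the Esnault--Harris conjecture: flat automorphic bundles have torsion Chern classes in the Chow ring.
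\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The Chern classes of automorphic vector bundles on a Shimura variety generate its tautological ring. Describing this ring amounts to answering two questions.

The first is whether these classes satisfy the relations that hold on the compact dual, or equivalently, whether flat automorphic bundles have trivial rational Chern classes. Esnault and Harris \cite{EH} conjectured that this is so in the Chow ring. It is known for Siegel varieties \cite{vdG,EV} and for the good reductions of varieties of Hodge type \cite{WZ}. The second question is which further relations appear when the variety is not proper. For $\mathcal A_g$, van der Geer \cite{vdG} showed that they are generated by $\lambda_g=0$. For the real cohomology of locally symmetric spaces, see Franke \cite{Fr}.

Over function fields, the same questions arise for moduli of shtukas with fixed, for instance generic, legs. Feng, Yun and Zhang \cite[\S1.4]{FYZ} introduced the tautological ring in this setting and answered the first question in $\ell$-adic cohomology. They observed that the failure of properness forces more relations, and left these undetermined. The earlier results in Chow groups that we know of concern divisor classes; see \cite{Di}.

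We answer the first question in the Chow ring for all reductive groups over the field of constants. We answer the second, in both the Chow ring and cohomology, for $\GL_n$ and $\PGL_n$ with any number of legs.

\subsection{Main result}
Let $X$ be a smooth, projective, geometrically connected curve over $\FF_q$. For an $\FF_q$-scheme $S$, put $X_S=X\times S$, and write $\ta\cE$ for the pullback of a bundle $\cE$ on $X_S$ along $\mathrm{id}_X\times\Fr_S$. Put $\FF=\overline{\FF}_q$, and let $K\supset\FF$ be an algebraically closed field.

\subsubsection{Flat automorphic bundles}
A \emph{flat automorphic bundle} is obtained by restricting one of the $G$-bundles of a shtuka to a leg and applying a representation of $G$. Let $P$ be the monic characteristic polynomial of Frobenius on $H^1(X_\FF,\Ql)$.

\begin{thm}\label{thm:flat}
Let $G$ be a reductive group over $\FF_q$, and let $c\in\CH^j(BG)$ with $j\geq1$. Let $S$ be a smooth quasi-projective variety over $K$. Let $\cE$ be a $G$-bundle on $X_S$ that is isomorphic to $\ta\cE$ away from finitely many divisors $\{y\}\times S$ with $y\in X(K)$. Then for every $y\in X(K)$,
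\[
(q^j-1)\,P(q^j)\;c\bigl(\cE|_{\{y\}\times S}\bigr)=0\quad\text{in }\CH^j(S).
\]
\end{thm}

The integer $(q^j-1)P(q^j)$ is nonzero, since the roots of $P$ have absolute value $q^{1/2}$. The hypothesis holds for every family of $G$-shtukas with constant legs, whatever the modification types and the level. This gives the analogue of the Esnault--Harris conjecture, with an explicit bound on the torsion.

\subsubsection{The moduli stack and its tautological ring}
Fix $n\geq2$ and a sequence $\ud=(d_1,\dots,d_r)$ with $0<d_i<n$ and
\[
d_1+\dots+d_r=mn,\qquad m\in\ZZ_{>0}.
\]
Fix a point $o\in X(\FF)$. Let $\Sht_{\ud}\to X^r_\FF$ be the stack whose $S$-points consist of legs $x_1,\dots,x_r\in X(S)$ and a diagram of rank $n$ vector bundles on $X_S$
\[
\cE_0\subset\cE_1\subset\dots\subset\cE_r,\qquad \psi:\ta\cE_0\xrightarrow{\ \sim\ }\cE_r(-mo),
\]
where $\cS_i=\cE_i/\cE_{i-1}$ is a vector bundle of rank $d_i$ on the graph of $x_i$. The twist by $mo$ is only a normalization; see Remark \ref{rmk:normalization}. For $x\in X(K)^r$, denote the fibre over $x$ by $\Sht_{\ud,x}$. It is smooth of dimension $\sum_i d_i(n-d_i)$.

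Put $\cQ_i=\cE_{i-1}(x_i)/\cE_i$. Theorem \ref{thm:flat} gives $c(\cS_i)c(\cQ_i)=1$ with rational coefficients on $\Sht_{\ud,x}$. Let $\Gr(d,n)$ be the Grassmannian of $d$-planes in $n$-space. Sending the Chern classes of its universal subbundle and quotient to those of $\cS_i$ and $\cQ_i$ defines a ring homomorphism
\begin{equation}\label{eq:rho}
\rho:\CH^*\Bigl(\prod_{i=1}^r\Gr(d_i,n)\Bigr)_\QQ\longrightarrow\CH^*(\Sht_{\ud,x})_\QQ .
\end{equation}
Its image is the \emph{tautological ring} $R^*(\Sht_{\ud,x})$.

\subsubsection{Main result: modifications of length one}
We begin with $\ud=(1^r)$, where $r=mn$. The other cases will be deduced from this one. Put $z_i=c_1(\cS_i^\vee)$.

\begin{thm}\label{thm:one}
For every $x\in X(K)^r$, we have
\[
R^*(\Sht_{(1^r),x})\cong\QQ[z_1,\dots,z_r]\Big/\Bigl(\,\prod_{i\in I}z_i^{\,n-k}\ :\ 0\leq k<n,\ \ |I|=mk+1\Bigr),
\]
where $I$ runs over subsets of $\{1,\dots,r\}$. The cycle class map $R^*(\Sht_{(1^r),x})\otimes\Ql\to H^*(\Sht_{(1^r),x})$ is injective.
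\end{thm}

The relations with $k=0$ are those of $(\mathbb P^{n-1})^r$.

\subsubsection{Main result: general modification types}
Fix a complete flag $V_\bullet$ in $n$-space. For a subset $J\subset\{1,\dots,n\}$ of size $d$, let $\sigma_J$ be the class of the Schubert variety
\[
\{L\in\Gr(d,n):\dim(L\cap V_k)\geq|J\cap[1,k]|\text{ for all }k\}.
\]
For a tuple $\underline J=(J_1,\dots,J_r)$ with $|J_i|=d_i$, put $\sigma_{\underline J}=\sigma_{J_1}\times\dots\times\sigma_{J_r}$. We call $\sigma_{\underline J}$ \emph{semistable} if
\begin{equation}\label{eq:ss}
\sum_{i=1}^r|J_i\cap[1,k]|\leq mk\qquad\text{for all }1\leq k<n,
\end{equation}
and \emph{unstable} otherwise.

\begin{thm}\label{thm:main}
For every $x\in X(K)^r$, the kernel of \eqref{eq:rho} is spanned by the unstable Schubert classes. The semistable Schubert classes are linearly independent in $H^*(\Sht_{\ud,x})$.
\end{thm}

For $d=1$ we have $\sigma_{\{j\}}=z^{n-j}$, so Theorem \ref{thm:one} is a special case. In \S\ref{sec:dual} we restate Theorem \ref{thm:main} in terms of the dual group, and extend its cohomological part to all coweights. In \S\ref{sec:complete} we deduce the following bound.

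\begin{cor}\label{cor:complete}
If a proper variety $Y$ over $K$ admits a quasi-finite morphism to $\Sht_{\ud,x}$, then $\dim Y\leq\frac12\dim\Sht_{\ud,x}$. The bound is attained when $\ud=(1^r)$ and all the legs coincide.
\end{cor}

\begin{remark}\label{rmk:normalization}
By Lang's theorem, every line bundle of degree zero on $X_K$ has the form $\ta\cL\otimes\cL^{-1}$. Twisting by $\cL$ therefore replaces $mo$ by any divisor of degree $m$ on $X_K$, and does not change the Chern classes of $\cS_i$ and $\cQ_i$. Divisors supported on the legs give the usual stacks of $\GL_n$-shtukas with minuscule modifications. The corresponding stack for $\PGL_n$ is the quotient of $\Sht_{\ud,x}$ by the groupoid of line bundles on $X$. Pullback from this quotient is injective on rational Chow groups and on cohomology, so the theorems hold for $\PGL_n$ too.
\end{remark}

\begin{remark}
The legs may be generic or special, and they may collide, but they are held fixed. We do not determine the tautological ring of the total space over $X^r$. For groups other than $\GL_n$ and $\PGL_n$ we prove only Theorem \ref{thm:flat}.
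\end{remark}

\subsection{New ingredients}
The characteristic classes of the two bundles in a modification differ by a class supported on the leg. In cohomology this difference is computed in \cite{FYZ} for minuscule coweights, and in \cite[\S3]{WW} for all coweights. The relations of \cite{FYZ} come from combining it with Frobenius. Theorem \ref{thm:flat} follows the same plan. To run it in Chow groups, we use correspondences on $X$ in place of the K\"unneth formula.

The main work is to prove that unstable classes vanish. As with the generalized Mumford relations for vector bundles \cite{EK}, we integrate a vanishing Chern class over a family of objects of smaller rank $k$. The family has to be proper, so we allow its Frobenius map to degenerate, and ask only that it never become nilpotent. This condition has two consequences. It provides a nowhere vanishing torsion section, which kills an Euler class, much as a nonzero torsion section of an abelian scheme kills $\lambda_g$. It also keeps the supersingular locus away from the boundary, so that a Hasse invariant argument in the style of Deuring's mass formula shows that the relevant coefficient is positive.

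Degenerations with non-nilpotent Frobenius go back to Drinfeld \cite{Dr} and L.~Lafforgue \cite{La}. Our families are modelled on the Satake compactification of Drinfeld modular varieties \cite{Pi}. We construct them directly.

\subsection{Notations}\label{sec:notation}
We write $\Fr$ for the $q$-power Frobenius, $p:X_S\to S$ for the projection, and $\ta u$ for the pullback of a section $u$ along $\mathrm{id}_X\times\Fr_S$. Varieties are integral. Cohomology has coefficients in $\Ql$ with $\ell\nmid q$, and Tate twists are omitted. For a smooth Deligne--Mumford stack locally of finite type, $\CH^j(-)_\QQ$ and $H^j(-)$ denote the inverse limits over open substacks of finite type. Our reference for intersection theory is \cite{Fu}.

We use the following facts about stacks of $\GL_n$-shtukas. They apply to $\Sht_{\ud}$, on regarding $o$ as an extra leg of central type.
\begin{enumerate}
\item[(S1)] With minuscule or central modifications, these stacks are Deligne--Mumford and smooth over the space of legs. The relative dimension is the sum of the dimensions of the corresponding Grassmannians. On an open substack of finite type, a sufficiently deep level structure away from the legs gives a finite \'etale cover by a quasi-projective scheme. See \cite[\S2]{Va} and \cite[\S2]{VL}.
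\item[(S2)] The compactly supported cohomology sheaves on the space of legs are ind-smooth, that is, all their specialization maps are isomorphisms \cite{Xue}.
\end{enumerate}

\section{Flat automorphic bundles}
This section contains the proof of Theorem \ref{thm:flat}. Let $Z\subset\CH^j(X_S)$ be the subgroup generated by cycles supported on the divisors $\{y\}\times S$, for $y\in X(K)$. These divisors are pairwise disjoint and have trivial normal bundles, so restriction to any one of them kills $Z$. The operator
\[
\varphi=(\Fr_X\times\mathrm{id}_S)^*
\]
on $\CH^j(X_S)$ preserves $Z$.

\begin{lemma}\label{lem:weil}
The operator $(\varphi-1)P(\varphi)$ maps $\CH^j(X_S)$ into $Z$.
\end{lemma}

\begin{proof}
The operator $\varphi$ is induced by a correspondence $\Gamma\in\CH^1(X_K\times_KX_K)$. On the Jacobian, $\Gamma$ acts by the dual of the Frobenius endomorphism, whose characteristic polynomial is $P$. Thus $P(\Gamma)$ acts by zero on the Jacobian, and so it is a sum of horizontal and vertical divisor classes. It follows that the image of $P(\varphi)$ lies in $p^*\CH^j(S)+Z$. Finally, $\varphi$ is the identity on $p^*\CH^j(S)$.
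\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By the localization sequence, $c(\cE)\equiv c(\ta\cE)$ modulo $Z$. The composite of $\Fr_X\times\mathrm{id}_S$ and $\mathrm{id}_X\times\Fr_S$ is the absolute Frobenius of the smooth variety $X_S$, which acts on $\CH^j$ by $q^j$. Hence
\[
\varphi\,c(\cE)\equiv\varphi\,c(\ta\cE)=q^jc(\cE)\pmod Z.
\]
Lemma \ref{lem:weil} now gives $(q^j-1)P(q^j)c(\cE)\in Z$. Restrict to $\{y\}\times S$.
\end{proof}

\section{Constructing the relations}\label{sec:relations}
In this section we take $\ud=(1^r)$ and prove that the relations of Theorem \ref{thm:one} hold. By Theorem \ref{thm:flat}, we already know that $c_j(\cQ_i)=z_i^j$ and $z_i^n=0$.

\subsection{Test families}
\subsubsection{Setup}
Choose pairwise distinct closed points $v_1,\dots,v_r,\infty$ of $X$, none of them below $o$. Choose points $\bar x_1,\dots,\bar x_r,\bar\infty\in X(\FF)$ above them. Let $R=\FF[\![\varpi]\!]$. Since $R$ has infinite transcendence degree over $\FF$, we can lift the $\bar x_i$ to points $x_i\in X(R)$ such that $\operatorname{Spec}R\to X^r_\FF$ is dominant. Throughout this section, $K$ is an algebraic closure of the fraction field of $R$.

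Fix $1\leq k<n$ and a subset $I\subset\{1,\dots,r\}$ of size $s=mk+1$.

\begin{defn}\label{def:test}
A \emph{test family} over an $R$-scheme $T$ consists of vector bundles $\cF\subset\cF'$ of rank $k$ on $X_T$ and a homomorphism
\[
\phi:\ta\cF\longrightarrow\cF'(-mo).
\]
We require that $\cF'/\cF=\bigoplus_{i\in I}\cA_i$, where $\cA_i$ is a line bundle on the graph of $x_i$. We also write $\phi$ for the semilinear operator $u\mapsto\phi(\ta u)$, and require that at every geometric point $t$ of $T$:
\begin{enumerate}
\item[(a)] $\phi$ is nilpotent on $\cF|_{\infty\times t}$;
\item[(b)] $\phi$ is not nilpotent on the generic fibre of $\cF_t$.
\end{enumerate}
We regard $\cA_i$ as a line bundle on $T$, and put $h_i=c_1(\cA_i^\vee)$.
\end{defn}

At a geometric point $t$, the images of the iterates of $\phi$ on the generic fibre of $\cF_t$ stabilize to a subspace on which $\phi$ is bijective. This subspace is nonzero by (b). It determines saturated subbundles $\cG\subset\cF_t$ and $\cG'\subset\cF'_t$, and an injection of bundles of equal rank
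\begin{equation}\label{eq:stable}
\phi:\ta\cG\hookrightarrow\cG'(-mo).
\end{equation}

\subsubsection{The relations}
We need two results about test families. They will be proved in \S\ref{sec:euler} and \S\ref{sec:existence}.

\begin{prop}\label{prop:euler}
Let $T$ be a quasi-projective variety over $K$ carrying a test family. Let $S$ be a smooth quasi-projective variety over $K$ with a morphism to $\Sht_{(1^r),x}$. Then
\[
\prod_{i\in I}c_{n-1}(\cA_i^\vee\boxtimes\cQ_i)\cap[T\times_KS]=0\quad\text{in }\CH_*(T\times_KS)_\QQ .
\]
\end{prop}

\begin{prop}\label{prop:family}
There is a flat projective $R$-scheme $T$ of pure relative dimension $s(k-1)$, carrying a test family, such that the numbers
\[
\gamma_e=\int_{T_K}\prod_{i\in I}h_i^{e_i},\qquad e\in\ZZ_{\geq0}^I,\quad \sum_ie_i=s(k-1),
\]
have the following properties.
\begin{enumerate}
\item $\gamma_{(k-1,\dots,k-1)}>0$.
\item If $\gamma_e\neq0$, then there are $1\leq k'\leq k$ and $I'\subset I$ with $|I'|>mk'$, such that $e_i<k'$ for all $i\in I'$.
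\end{enumerate}
\end{prop}

\begin{thm}\label{thm:relations}
For $1\leq k<n$ and $|I|=mk+1$, the class $\prod_{i\in I}z_i^{n-k}$ vanishes in the rational Chow ring of every geometric fibre of $\Sht_{(1^r)}\to X^r_\FF$.
\end{thm}

\begin{proof}
First take the legs $x$ chosen above, and let $S$ be as in Proposition \ref{prop:euler}. Apply that proposition to each irreducible component of the scheme $T_K$ of Proposition \ref{prop:family}, and push forward to $S$. Since
\[
c_{n-1}(\cA_i^\vee\boxtimes\cQ_i)=\sum_{j=0}^{n-1}h_i^jz_i^{n-1-j},
\]
we obtain
\[
\sum_{e:\ e_i<n}\gamma_e\prod_{i\in I}z_i^{n-1-e_i}=0\quad\text{in }\CH^*(S)_\QQ .
\]
We argue by induction on $k$. Consider a term with $\gamma_e\neq0$, and take $k'$ and $I'$ as in Proposition \ref{prop:family}(2). If $k'<k$, the term is divisible by $\prod_{i\in I'}z_i^{n-k'}$, and so vanishes by induction. If $k'=k$, then $I'=I$, which forces $e=(k-1,\dots,k-1)$. The coefficient of this term is positive. Hence $\prod_{i\in I}z_i^{n-k}=0$ on $S$.

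Now take arbitrary legs and an open substack of finite type in $\Sht_{(1^r)}$. Choose a deep level $N$ away from these legs and from $o$. By (S1), we obtain a finite \'etale cover that is smooth and quasi-projective over $(X\smallsetminus N)^r_\FF$. Our class vanishes on its fibre over $x$. Field extensions are injective on rational Chow groups, so the class vanishes on its generic fibre. By specialization \cite[\S20.3]{Fu}, it vanishes on every fibre.
\end{proof}

\subsection{Proof of Proposition \ref{prop:euler}}\label{sec:euler}
Since the coefficients are rational, we are free to replace $T$ by a finite cover and $S$ by a finite \'etale cover. Put $Y=T\times_KS$. Note that the legs $x_i\in X(K)$ are distinct, and that none of them lies above a closed point of $X$.

\subsubsection{A nowhere vanishing torsion section}

\begin{lemma}\label{lem:torsion}
After passing to such covers, there are a reduced divisor $N\subset X$, away from $\infty$ and $o$, and a homomorphism $\xi:\cF|_{N\times Y}\to\cE_0|_{N\times Y}$ that is nonzero at every point of $Y$ and satisfies $\psi\circ\ta\xi=\xi\circ\phi$.
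\end{lemma}

\begin{proof}
Let $t$ be a closed point of $T$. By \eqref{eq:stable}, $\phi$ is non-nilpotent on $\cF|_{v\times t}$ for almost all closed points $v$ of $X$. For fixed $v$, this is an open condition on $t$. By quasi-compactness, we can choose $N$ so that $\phi$ is non-nilpotent on $\cF|_{N\times t}$ for every $t$.

Let $\Lambda\to T$ be the scheme of sections $\lambda$ of $\cF^\vee|_N$ with $\ta\lambda=\lambda\circ\phi$. In local coordinates on the vector bundle $p_*(\cF^\vee|_N)$, its equations express the $q$-th power of each coordinate as a linear form. So $\Lambda$ is finite and flat over $T$. It is an $\cO_N$-module scheme, and its factor at $v\in N$ has degree $q^{k\deg v}$. In particular, the points of each geometric fibre form an $\cO_N$-module generated by $k$ elements. This module is nonzero, because a non-nilpotent Frobenius-semilinear operator over an algebraically closed field has a nonzero invariant functional.

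Replace $T$ by its normalization in a finite extension of its function field over which all points of the geometric generic fibre of $\Lambda$ are rational. These points extend to sections of $\Lambda$. By flatness, every irreducible component of $\Lambda$ dominates $T$, so the sections cover $\Lambda$. Choose $k$ sections $\lambda_1,\dots,\lambda_k$ that generate all of them over $\cO_N$. They then generate the points of every geometric fibre, and so they have no common zero.

By Lang's theorem, after a finite \'etale cover of $S$, the bundle $\cE_0|_N$ has a basis $b_1,\dots,b_n$ with $\psi(\ta b_j)=b_j$. Since $k\leq n$, we can take $\xi=\sum_{j=1}^kb_j\otimes\lambda_j$.
\end{proof}

\subsubsection{A finite map of vector bundles}
On $X_Y$, put $\cH=\mathcal Hom(\cF,\cE_0)$. Let $\cH_0\subset\cH$ consist of the maps that carry $\cF'$ into $\cE_r$. Near $x_i$, a map $\cF\to\cE_0$ induces a map $\cF'/\cF\to\cE_0(x_i)/\cE_r=\cQ_i$. This gives an exact sequence
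\[
0\longrightarrow\cH_0\longrightarrow\cH\longrightarrow\bigoplus_{i\in I}\cA_i^\vee\boxtimes\cQ_i\longrightarrow0 .
\]
Choose a positive multiple $D$ of $\infty$ with $R^1p_*\cH_0(D)=0$. We obtain vector bundles on $Y$
\[
V=p_*\cH_0(D),\qquad U=p_*\cH(D),\qquad W=p_*\ta\cH(D)=\Fr_Y^*U,
\]
and $U/V=\bigoplus_{i\in I}\cA_i^\vee\boxtimes\cQ_i$. For $\epsilon\in\mathbb A^1$, define a morphism of total spaces
\[
f_\epsilon:V\longrightarrow W,\qquad f_\epsilon(u)=\ta u-\epsilon\,\psi^{-1}\circ u\circ\phi .
\]
Locally on $Y$, compose it with a projection $W\to\Fr_Y^*V$. The coordinates of the composite are $u_a^q-\epsilon\,l_a(u)$, where the $l_a$ are linear forms. Hence the family $V\times\mathbb A^1\to W\times\mathbb A^1$ is finite. The map $f_0$ is the relative Frobenius of $V$ followed by the inclusion $\Fr_Y^*V\subset W$. Therefore
\begin{equation}\label{eq:homotopy}
f_{1*}[V]=f_{0*}[V]=q^{\rk V}\,[\Fr_Y^*V]\quad\text{in }\CH_*(W).
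\end{equation}
The same holds after base change to any variety over $Y$.

\subsubsection{A section that misses the image}
Trivialize $\cO_X(N)|_N$ over $\FF_q$. Let $Y'\to Y$ be the scheme of sections $u$ of $\cH_0(D+N)$ whose polar part along $N$ is $\xi$. It is a torsor under $V$, so pullback to $Y'$ is an isomorphism on Chow groups. By Lemma \ref{lem:torsion},
\[
w=\ta u-\psi^{-1}\circ u\circ\phi
\]
has no pole along $N$. Thus $w$ is a section of $W$ over $Y'$.

We claim that $w$ does not meet the image of $f_1$. Otherwise, at some geometric point $y$, we have $w=f_1(u_0)$ with $u_0\in V_y$. Then $u'=u-u_0$ is a rational map from $\cF_y$ to $\cE_{0,y}$ with $\psi\circ\ta u'=u'\circ\phi$. It is nonzero, because its polar part is $\xi$. Multiply it by a power of a uniformizer of $X$ at $\infty$, so that it is regular along $\infty\times y$ and its restriction there is nonzero. This restriction intertwines the nilpotent operator $\phi$ with the bijective operator $\psi$, which is impossible.

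The Gysin maps of $w$ and of the zero section agree, since both are inverse to flat pullback. Applying them to \eqref{eq:homotopy} over $Y'$ gives
\[
0=q^{\rk V}\,c_{\mathrm{top}}\bigl(\Fr^*(U/V)\bigr)\cap[Y']=q^{\rk U}\,c_{\mathrm{top}}(U/V)\cap[Y'] .
\]
This proves Proposition \ref{prop:euler}.\qed

\subsection{Heights and Hasse invariants}
We will compute the numbers $\gamma_e$ on the special fibre $T_\FF$, where the legs become the points $\bar x_i$. In this subsection, $T$ is an $R$-scheme of finite type carrying a test family.

\subsubsection{Local operators}
Let $v$ be one of the points $v_i$ with $i\in I$, or $\infty$. Let $\delta=\deg v$, and let $\pi$ be a uniformizer of $X$ at $v$. Frobenius permutes the $\delta$ points above $v$ cyclically. Write $\hF$ and $\hF'$ for the completions of $\cF$ and $\cF'$ along the chosen point $\bar x_i$ or $\bar\infty$. We work over $T_\FF$ in the first case and over $T$ in the second. The iterate $\Phi=\phi^\delta$ defines an operator on $\hF[1/\pi]$. It commutes with $\pi$, raises scalars from the base to the power $q^\delta$, and satisfies
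\[
\Phi(\hF)\subset\hF' .
\]
At $\bar\infty$ we have $\hF'=\hF$. At $\bar x_i$ we have $\pi\hF'\subset\hF\subset\hF'$ and $\hF'/\hF=\cA_i$.

For a closed point $t\in T_\FF$, define the \emph{height} at $\bar x_i$ by
\[
\hgt_i(t)=\min\{j\geq1:\Phi^j(\pi\hF'_t)\not\subset\hF_t\},
\]
with the value $+\infty$ if there is no such $j$. We call $t$ \emph{supersingular} if $\hgt_i(t)\geq k$ for all $i\in I$.

\begin{lemma}\label{lem:height}
For every closed point $t\in T_\FF$, there are $1\leq k'\leq k$ and $I'\subset I$ with $|I'|>mk'$, such that $\hgt_i(t)\leq k'$ for all $i\in I'$. In particular, all the heights of a supersingular point equal $k$.
\end{lemma}

\begin{proof}
Let $k'$ be the rank of the bundle $\cG$ in \eqref{eq:stable}. Let $I_1$ be the set of $i\in I$ such that $\cG'\neq\cG$ at $\bar x_i$. Comparing degrees, we see that the cokernel of \eqref{eq:stable} has length $|I_1|-mk'$. By condition (a), part of it lies above $\infty$. Hence its support meets the points above at most $|I_1|-mk'-1$ of the $v_i$. Remove these indices from $I_1$ to obtain $I'$. Then $|I'|\geq mk'+1$.

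For $i\in I'$, we have $\Phi(\hG)=\hG'$ at $\bar x_i$, and $\hG'/\hG$ has length one. Thus $\Phi$ increases by one the length of any lattice relative to $\hG$. The lattice $\pi\hG'$ has relative length $1-k'$, so $\Phi^{k'}(\pi\hG')$ has relative length $1$. It is therefore not contained in $\hG$. Since $\cG$ is saturated, it is not contained in $\hF_t$ either. Hence $\hgt_i(t)\leq k'$.

At a supersingular point we must have $k'=k$, and then $I'=I$.
\end{proof}

\subsubsection{Intersection numbers}
Let $Y\subset T_\FF$ be a closed subvariety, and suppose that $\Phi^l(\pi\hF')\subset\hF$ holds at $\bar x_i$ over $Y$, for all $0\leq l<j$. Then $\Phi^j(\pi\hF')\subset\hF'$ and $\Phi^j(\pi\hF)\subset\Phi^{j-1}(\pi\hF')\subset\hF$. So $a\mapsto\Phi^j(\pi a)$ induces a $q^{\delta j}$-linear endomorphism of $\cA_i|_Y$. This is a section
\[
H_{i,j}\in\Gamma\bigl(Y,\cA_i^{\otimes(1-q^{\delta j})}\bigr),
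\]
and it vanishes exactly at the points where $\hgt_i>j$.

Suppose that the minimum $j$ of $\hgt_i$ on $Y$ is finite. Since $Y$ is reduced, the sections $H_{i,1},\dots,H_{i,j-1}$ are successively defined and zero, while $H_{i,j}\neq0$. We conclude that
\begin{equation}\label{eq:hasse}
(q^{\delta j}-1)\,h_i\cap[Y]=[\operatorname{div}H_{i,j}]
\end{equation}
is represented by an effective cycle with support $Y\cap\{\hgt_i>j\}$.

\begin{lemma}\label{lem:positive}
Let $Y\subset T_\FF$ be a projective subvariety. Let $a,e\in\ZZ_{\geq0}^I$ satisfy $\sum_ie_i=\dim Y$, and $\hgt_i>a_i$ on $Y$ for all $i$. Write $h^e=\prod_ih_i^{e_i}$.
\begin{enumerate}
\item If $\int_Yh^e\neq0$, then some closed point of $Y$ satisfies $\hgt_i>a_i+e_i$ for all $i$.
\item Suppose that $a_i+e_i=k-1$ for all $i$. Then $\int_Yh^e\geq0$. The inequality is strict if $Y$ contains an isolated point of the supersingular locus.
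\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are clear if $\dim Y=0$. We argue by induction on $\dim Y$.

(1) Choose $i$ with $e_i>0$. The class $h_i\cap[Y]$ is a rational combination of prime divisors on which $\hgt_i>a_i+1$. Indeed, if $\hgt_i$ is infinite on all of $Y$, any representative will do, and otherwise we use \eqref{eq:hasse}. Apply the induction hypothesis to these divisors, with $(a_i,e_i)$ replaced by $(a_i+1,e_i-1)$.

(2) If $Y$ has no supersingular point, the integral is zero by (1). Otherwise, by Lemma \ref{lem:height}, each $\hgt_i$ has a finite minimum on $Y$. The combination in (1) can then be taken effective, and nonnegativity follows by induction.

Suppose that $y\in Y$ is an isolated supersingular point. Since $\dim Y>0$, there is an index $i$ for which $j=\min_Y\hgt_i$ is less than $k$. Then $a_i<j\leq k-1$, so $e_i>0$. Use this index in \eqref{eq:hasse}. The effective divisor there passes through $y$. By induction, a component through $y$ contributes positively, and all the others contribute nonnegatively.
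\end{proof}

\subsection{Proof of Proposition \ref{prop:family}}\label{sec:existence}
We construct a test family with an isolated supersingular point, and then compactify it.

\subsubsection{A supersingular point}
Let $\mathcal M$ be the stack over $R$ of triples $(\cF,\cF',\phi)$ as in Definition \ref{def:test}, with (a) and (b) replaced by the condition that $\phi$ is injective and its cokernel is a line bundle on $\{\bar\infty\}\times T$. This is a stack of $\GL_k$-shtukas. By (S1), it is smooth over $R$ of relative dimension $(s+1)(k-1)$.

Using an Eisenstein polynomial, choose a separable cover $g:X'\to X$ of degree $k$ that is totally ramified at $\infty$ and at each $v_i$. The smooth projective curve $X'$ is then geometrically connected. Let $\bar x_i'$ and $\bar\infty'$ be the points above $\bar x_i$ and $\bar\infty$. Since $s=mk+1$, Lang's theorem provides a line bundle $\cL$ on $X'_\FF$ with
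\[
\ta\cL\cong\cL\Bigl(\sum_{i\in I}\bar x'_i-m\,g^*o-\bar\infty'\Bigr).
\]
The bundles $\cF_y=g_*\cL$ and $\cF'_y=g_*\cL(\sum_{i\in I}\bar x'_i)$ define a point $y\in\mathcal M(\FF)$.

At $\bar x_i$ and at $\bar\infty$, give $\hF_y[1/\pi]$ the valuation defined by the order of vanishing of sections of $\cL$. Then $\hF_y$ consists of the elements of nonnegative valuation, and $\pi$ raises valuations by $k$. The operator $\Phi$ lowers valuations by one at $\bar x_i$, and raises them by one at $\bar\infty$. Hence $y$ satisfies (a) and (b), and all its heights equal $k$.

\subsubsection{A family through this point}
Let $M\to\mathcal M$ be an affine \'etale neighbourhood of $y$, which we shrink as needed. At $\bar\infty$, choose $b\in\hF$ of valuation zero at $y$. Then $b,\Phi b,\dots,\Phi^{k-1}b$ is a basis of $\hF$. Write
\[
\Phi^kb\equiv\sum_{j=0}^{k-1}c_j\Phi^jb\pmod\pi,\qquad c_j\in\cO(M).
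\]
The determinant of $\Phi$ vanishes modulo $\pi$, so $c_0=0$. Thus (a) holds on the closed subscheme $M'\subset M$ defined by the $k-1$ equations $c_1=\dots=c_{k-1}=0$. Condition (b) holds everywhere, so $M'$ carries a test family.

Over $M'_\FF$, choose for each $i\in I$ an element $a\in\hF'$ at $\bar x_i$ that generates $\cA_i$. Put $b_0=\pi a$. Define functions $f_{i,j}$ and elements $b_j\in\hF$ recursively by
\[
\Phi b_{j-1}=f_{i,j}\,a+b_j,\qquad 1\leq j\leq k-1 .
\]
Where $f_{i,1},\dots,f_{i,j-1}$ vanish, $f_{i,j}$ represents $H_{i,j}$. So the $s(k-1)$ functions $f_{i,j}$ define a subscheme $M^{\mathrm{ss}}\subset M'_\FF$ whose closed points are the supersingular points.

\begin{lemma}\label{lem:rigid}
The tangent space of $M^{\mathrm{ss}}$ at $y$ is zero.
\end{lemma}

\begin{proof}
A tangent vector gives a deformation $(\cF,\cF',\phi)$ of $y$ over $\FF[\epsilon]/(\epsilon^2)$. Since Frobenius kills $\epsilon$, the bundle $\ta\cF$ is canonically the constant deformation of $\ta\cF_y$. The map $\phi\circ\phi_y^{-1}$ therefore identifies our deformation with the constant one away from the points $\bar x_i$ and $\bar\infty$, compatibly with $\phi$. Under this identification,
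\[
\Phi(u_0+\epsilon u_1)=\Phi_y(u_0),
\]
so every value of $\Phi$ is a constant vector. It remains to check that the lattices at $\bar x_i$ and $\bar\infty$ are constant.

At $\bar x_i$, the lattice $\hF'$ is the image of $\ta\cF$, so it is constant. The equations $f_{i,j}=0$ say that the constant vectors $\Phi^j(\pi a)$, for $1\leq j\leq k-1$, lie in $\hF$. At $y$ they have valuations $k-2,\dots,0$, and $\pi\hF'_y$ consists of the elements of valuation at least $k-1$. By Nakayama's lemma, these vectors and $\pi\hF'$ generate $\hF$. So $\hF$ is constant.

At $\bar\infty$, the equations $c_j=0$ say that the constant vector $\pi^{-1}\Phi^kb$ lies in $\hF$. It has valuation zero at $y$. Together with the image of $\ta\cF$, it therefore generates $\hF$. So $\hF$ is constant here too.

The deformation is thus trivial. Since $M\to\mathcal M$ is \'etale, the tangent vector is zero.
\end{proof}

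Let $T^\circ$ be an irreducible component of $M'$ through $y$, with its reduced structure. Counting equations gives $\dim\cO_{T^\circ,y}\geq1+s(k-1)$. Lemma \ref{lem:rigid} gives $\dim\cO_{T^\circ,y}/(\varpi)\leq s(k-1)$. Hence $T^\circ$ is flat over $R$ of relative dimension $s(k-1)$, and $y$ is an isolated point of its supersingular locus.

\subsubsection{Rescaling a cyclic vector}
The generic fibre of $\cF_y$ has no proper nonzero $\phi$-stable subspace. Indeed, by (a), the corresponding subbundle and quotient would both contribute to the cokernel of $\phi$ above $\infty$, and this cokernel has length one.

Let $\eta\in X_{T^\circ}$ be the generic point of $X_y$. Choose a rational section $u$ of $\cF$ that is regular and nonzero at $\eta$. By the previous paragraph, $u,\phi u,\dots,\phi^{k-1}u$ is a basis of $\cF$ at $\eta$. Write
\[
\phi^ku=\sum_{j=0}^{k-1}\frac{\alpha_j}{\beta}\,\phi^ju,\qquad \alpha_j,\beta\in\cO(X\smallsetminus\infty)\otimes_{\FF_q}\cO(T^\circ),
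\]
with $\beta$ a unit at $\eta$. Since $\phi$ is an isomorphism at $\eta$, the function $\alpha_0$ is also a unit there. The \emph{coefficients} of such a function are its coordinates in a fixed $\FF_q$-basis of $\cO(X\smallsetminus\infty)$. The function is a unit at the generic point of a fibre $X_t$ exactly when one of its coefficients is a unit at $t$.

After shrinking $T^\circ$ around $y$, we may assume that the coefficients of $\beta$ generate the unit ideal, and that those of $\alpha_0$ do too. Clearing denominators and shrinking again, we also obtain a relative effective Cartier divisor $\Delta\subset X_{T^\circ}$ and a fibrewise injective map
\begin{equation}\label{eq:embed}
\cF\subset\bigoplus_{j=0}^{k-1}\cO(\Delta)\cdot\phi^ju .
\end{equation}

Let $T$ be an integral projective $R$-scheme containing $T^\circ$ as an open subscheme. Let $\mathfrak a_j$ and $\mathfrak b$ be the fractional ideal sheaves on $T$ generated by the coefficients of $\alpha_j$ and $\beta$. Put $w_j=q^k-q^j$ for $0\leq j<k$, and let $w$ be their product. After blowing up $T$, we may assume that $\mathfrak b$ is invertible, and then that
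\[
\mathfrak c=\sum_{j=0}^{k-1}(\mathfrak a_j\mathfrak b^{-1})^{w/w_j}
\]
is invertible. Both are the unit ideal on $T^\circ$, so $T^\circ$ is unchanged.

Next, normalize $T$ in a finite extension of its function field that contains $w$-th roots of generators of $\mathfrak c$ on a finite open cover. Then $\mathfrak c=\mathfrak d^w$ for an invertible fractional ideal $\mathfrak d$. We replace $T^\circ$ by its preimage, and $y$ by a point above it. The normalization is finite, so $y$ remains an isolated supersingular point.

Let $c$ be a local generator of $\mathfrak d^{-1}$. Since $\phi^j(cu)=c^{q^j}\phi^ju$, we have
\begin{equation}\label{eq:companion}
\phi^k(cu)=\sum_{j=0}^{k-1}\frac{c^{w_j}\alpha_j}{\beta}\,\phi^j(cu).
\end{equation}
The ideals $(c^{w_j}\mathfrak a_j\mathfrak b^{-1})^{w/w_j}$ sum to $\cO_T$. By normality, each $c^{w_j}\mathfrak a_j\mathfrak b^{-1}$ is contained in $\cO_T$, and at every point one of them is the unit ideal. Hence, at the generic point of every fibre $X_t$, all the scalars in \eqref{eq:companion} are regular and at least one is a unit.

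Consider the vector bundle
\[
\cB=\bigoplus_{j=0}^{k-1}p^*\mathfrak d^{-q^j}\cdot\phi^ju
\]
on $X_T$. We have just shown that $\phi$ preserves $\cB$ at the generic point of every fibre, and that $\phi^k$ has nonzero reduction there. A nilpotent semilinear operator in dimension $k$ satisfies $\phi^k=0$, so this reduction is not nilpotent.

\subsubsection{Extending the bundles}
Consider the scheme over $T$ that parametrizes the following data:
\begin{itemize}
\item an effective divisor $\Delta$ on $X$, of the same degree as in \eqref{eq:embed};
\item a subsheaf $\cF\subset\cB(\Delta)$ whose quotient is finite and flat over the base, of the same length as in \eqref{eq:embed};
\item a line $\cA_i$ in $\cF(x_i)|_{x_i}$ for each $i\in I$.
\end{itemize}
It is built from a symmetric power of $X$, a Quot scheme and projective bundles, so it is projective over $T$. Our family defines a section over $T^\circ$. Replace $T$ by the normalization of the closure of this section. This leaves $T^\circ$ unchanged. Now $\cF\subset\cF'$ extend to vector bundles on $X_T$ with quotient of the required form, and both agree with $\cB$ at the generic point of every fibre.

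A point of codimension one in the normal scheme $X_T$ either lies above the generic point of $T$, or is the generic point of a fibre. In both cases $\phi:\ta\cF\dashrightarrow\cF'(-mo)$ is regular at that point. Hence $\phi$ is regular everywhere. Condition (b) was checked above. For (a), a fixed power of $\phi$ vanishes on $\infty\times T^\circ$, and so it vanishes on $\infty\times T$ by density. We have obtained a test family over $T$.

\subsubsection{End of the proof}
The scheme $T$ is integral, and is flat and projective over $R$ of relative dimension $s(k-1)$. By flatness, $\gamma_e=\int_{T_\FF}h^e$. This is a combination, with positive multiplicities, of the integrals over the irreducible components of $T_\FF$. Apply Lemma \ref{lem:positive} to each component with $a=0$.

One component contains the isolated supersingular point $y$, so $\gamma_{(k-1,\dots,k-1)}>0$. If $\gamma_e\neq0$, then some closed point satisfies $\hgt_i>e_i$ for all $i$. Lemma \ref{lem:height}, applied at that point, supplies $k'$ and $I'$. This proves Proposition \ref{prop:family}.\qed

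\section{Completeness of the relations and the dual group}
In this section we show that there are no further relations, and then pass to arbitrary modification types. The field $K$ and the legs are again arbitrary.

\subsection{Proof of Theorem \ref{thm:one}}
Let $\mathfrak k_x$ be the kernel of $\Ql[z_1,\dots,z_r]\to H^*(\Sht_{(1^r),x})$. The monomials outside the ideal of Theorem \ref{thm:one} are exactly the semistable ones. By Theorem \ref{thm:relations}, it suffices to prove that they are linearly independent modulo $\mathfrak k_x$.

\begin{lemma}\label{lem:monomial}
The ideal $\mathfrak k_x$ does not depend on $x$. It is spanned by monomials, and is stable under permutations of the variables.
\end{lemma}

\begin{proof}
A homogeneous polynomial in the $z_i$ defines a cohomology class on the total space $\Sht_{(1^r)}$. Cup product with this class, followed by the trace, maps the compactly supported cohomology sheaf of complementary degree to the constant sheaf on $X^r_\FF$. By Poincar\'e duality, the stalk of this map at $x$ is zero exactly when the polynomial lies in $\mathfrak k_x$. By (S2), this condition does not depend on $x$. Write $\mathfrak k=\mathfrak k_x$.

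When the legs are distinct, the modifications can be performed in any order. This gives isomorphisms between fibres that permute the $z_i$. So $\mathfrak k$ is stable under permutations.

The partial Frobenius sends a shtuka to the chain
\[
\cE_1\subset\dots\subset\cE_r\cong\ta\cE_0(mo)\subset\ta\cE_1(mo).
\]
It is a morphism between two fibres, and it pulls $(z_1,\dots,z_r)$ back to $(z_2,\dots,z_r,qz_1)$. Hence $\mathfrak k$ is stable under multiplying any one variable by $q$. The joint eigenspaces of these operators are the lines spanned by monomials.
\end{proof}

Take $x=(o,\dots,o)$. Consider the chains with $\cE_{an}=\cO(ao)^{\oplus n}$ for $0\leq a\leq m$, with $\psi$ the identity of $\cO^{\oplus n}$. They are parametrized by $m$ complete flags in $n$-space, which gives a morphism
\begin{equation}\label{eq:flags}
(\mathrm{Fl}_n)^m\longrightarrow\Sht_{(1^r),x}.
\end{equation}
The monomial
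\[
\mu=\prod_{a=0}^{m-1}\prod_{j=1}^nz_{an+j}^{\,n-j}
\]
pulls back to the class of a point. Hence $\mu\notin\mathfrak k$.

Now let $\prod_iz_i^{n-j_i}$ be semistable. After permuting the variables, we may assume that $j_1\leq\dots\leq j_r$. Then \eqref{eq:ss} says that $j_i\geq\lceil i/m\rceil$, so the monomial divides $\mu$. Thus no semistable monomial lies in $\mathfrak k$. Since $\mathfrak k$ is spanned by monomials, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $\tilde x$ be the tuple of $mn$ legs in which $x_i$ is repeated $d_i$ times. Let $\mathrm{Fl}$ be the bundle over $\Sht_{\ud,x}$ of complete flags in all the $\cS_i$. Refining the chain $\cE_\bullet$ by these flags gives a diagram
\[
\Sht_{\ud,x}\xleftarrow{\ \mathrm{pr}\ }\mathrm{Fl}\xrightarrow{\ \iota\ }\Sht_{(1^{mn}),\tilde x}.
\]
Index the divisor classes on the right as $z_{i,a}$, for $1\leq a\leq d_i$. They restrict to the Chern roots of $\cS_i^\vee$. Write $J_i=\{j_{i,1}<\dots<j_{i,d_i}\}$. The class $\sigma_{J_i}$ is given by the Schur polynomial
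\begin{equation}\label{eq:schur}
\det\bigl(z_{i,a}^{\,n-j_{i,b}}\bigr)_{a,b}\Big/\prod_{a<b}(z_{i,a}-z_{i,b}).
\end{equation}
The pushforward formula for flag bundles therefore gives
\[
\rho(\sigma_{\underline J})=\pm\,\mathrm{pr}_*\,\iota^*\prod_{i,a}z_{i,a}^{\,n-j_{i,a}} .
\]
The monomial on the right is unstable exactly when $\sigma_{\underline J}$ is. By Theorem \ref{thm:one}, all unstable Schubert classes lie in $\ker\rho$.

For the independence, work on $\Sht_{(1^{mn}),\tilde x}$. The total quotient of the $i$-th block of the chain pushes forward to a vector bundle of rank $d_i$ with a complete flag. A uniformizer of $X_K$ at $x_i$ acts on it by a strictly triangular endomorphism. The map $\iota$ identifies $\mathrm{Fl}$ with the common zero scheme of these endomorphisms. By (S1), $\mathrm{Fl}$ is smooth of codimension $\sum_i\binom{d_i}2$, which is the number of equations. Hence
\[
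\iota_*1=\pm\prod_i\prod_{a<b}(z_{i,a}-z_{i,b}).
\]
By \eqref{eq:schur} and the projection formula,
\[
\iota_*\,\mathrm{pr}^*\rho(\sigma_{\underline J})=\pm\prod_i\det\bigl(z_{i,a}^{\,n-j_{i,b}}\bigr)_{a,b}.
\]
If $\sigma_{\underline J}$ is semistable, the right side is a nonzero combination of semistable monomials. Different tuples $\underline J$ involve disjoint sets of monomials. By Theorem \ref{thm:one}, these classes are linearly independent in cohomology. So are the semistable classes $\rho(\sigma_{\underline J})$.\qed

\subsection{Description on the dual side}\label{sec:dual}
Geometric Satake \cite{MV} lets us treat all coweights. As in \cite[\S3]{WW}, we use convolution to reduce to the standard representation.

Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be a tuple of partitions with at most $n$ parts and total size $mn$. Define $\Sht_{\leq\lambda,x}$ as before, but require the relative position of $\cE_{i-1}\subset\cE_i$ to be at most $\lambda_i$. Let $\Gr_{\leq\lambda_i}$ be the corresponding affine Schubert variety. Restriction to the formal discs at the legs gives a map $\varepsilon$ from $\Sht_{\leq\lambda,x}$ to the product of the local Hecke stacks. It pulls the intersection complex back to the intersection complex, up to shift \cite[\S2]{VL}. We obtain a map
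\begin{equation}\label{eq:IH}
\bigotimes_{i=1}^rI\!H^*_{\GL_n}(\Gr_{\leq\lambda_i})\longrightarrow I\!H^*(\Sht_{\leq\lambda,x}).
\end{equation}
Dividing the source by the equivariant parameters gives the representation
\[
V_\lambda=\bigotimes_{i=1}^rI\!H^*(\Gr_{\leq\lambda_i})=\bigotimes_{i=1}^rV_{\lambda_i}
\]
of the dual group $\GL_n$. Write $V_\lambda(\nu)$ for its weight spaces, and $\leq$ for the dominance order.

\begin{thm}\label{thm:dual}
The map \eqref{eq:IH} factors through $V_\lambda$, and its kernel on $V_\lambda$ is
\[
\bigoplus_{\nu\,\not\leq\,(m,\dots,m)}V_\lambda(\nu).
\]
\end{thm}

\begin{proof}
For any equivariant perverse sheaves $\mathcal K_i$ supported on $\Gr_{\leq(|\lambda_i|,0,\dots,0)}$, pullback along $\varepsilon$ defines a map from $\bigotimes_iH^*_{\GL_n}(\mathcal K_i)$ to the cohomology of $\varepsilon^*(\boxtimes_i\mathcal K_i)$. This map and the weight decomposition are both natural in the $\mathcal K_i$. So the assertion passes to direct summands. Since $V_{\lambda_i}$ is a summand of $\mathrm{Std}^{\otimes|\lambda_i|}$, we may take $\mathcal K_i$ to be the corresponding convolution power.

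By proper base change, the target is then $H^*(\Sht_{(1^{mn}),\tilde x})$, where $\tilde x$ repeats $x_i$ exactly $|\lambda_i|$ times. The equivariant parameters act by zero, by Theorem \ref{thm:flat}. The induced map is the tautological map of Theorem \ref{thm:one}.

It remains to identify the weights. In $\mathrm{Std}=H^*(\mathbb P^{n-1})$, the class $z^{n-j}$ spans the $j$-th weight space. The tensor structure on cohomology is defined by the fusion family, whose general fibre is a product of projective spaces, and the classes $z_a$ extend over this family. Hence $\prod_az_a^{n-j_a}$ is a pure tensor, of the weight $\nu$ given by $\nu_j=\#\{a:j_a=j\}$. Condition \eqref{eq:ss} says precisely that $\nu\leq(m,\dots,m)$.
\end{proof}

\section{Examples and applications}
We finish by making the ring explicit in some cases, and by proving Corollary \ref{cor:complete}. The codimension of $\sigma_J$ in $\Gr(d,n)$ is $\sum_{j\in J}(n-j)-\binom d2$. Summing over the legs gives
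\begin{equation}\label{eq:degree}
\deg\sigma_{\underline J}=\tfrac12\dim\Sht_{\ud,x}-\sum_{k=1}^{n-1}\Bigl(mk-\sum_{i=1}^r|J_i\cap[1,k]|\Bigr).
\end{equation}
In particular, $R^*(\Sht_{\ud,x})$ vanishes in degrees above half the dimension.

\subsection{Explicit presentations}
\subsubsection{Drinfeld shtukas}
Let $\ud=(1,n-1)$, and put $z=c_1(\cS_1^\vee)$ and $z'=c_1(\cQ_2)$. If $J_1=\{a\}$ and $J_2$ is the complement of $\{b\}$, then $\sigma_{\underline J}=z^{n-a}z'^{\,b-1}$. This class is semistable exactly when $a\geq b$. Hence
\[
R^*(\Sht_{\ud,x})=\QQ[z,z']/(z,z')^n .
\]

\subsubsection{Rank two}
For $n=2$ and $r=2m$, the ring is the quotient of $\QQ[z_1,\dots,z_r]/(z_1^2,\dots,z_r^2)$ by all classes of degree greater than $m$.

\subsubsection{Parking functions}
For $\ud=(1^n)$, the ideal in Theorem \ref{thm:one} is generated by the monomials $(z_{i_1}\cdots z_{i_l})^{n-l+1}$ with $i_1<\dots<i_l$. This is the ideal studied by Postnikov and Shapiro \cite{PS}. The exponent vectors of the surviving monomials are the parking functions, so the ring has dimension $(n+1)^{n-1}$. Table \ref{tab:small} lists some small cases.

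\begin{table}[ht]
\centering
\caption{Dimensions of the graded pieces of $R^*(\Sht_{\ud,x})$}
\label{tab:small}
\[
\begin{array}{c|c|c|l}
n&\ud&\dim\Sht_{\ud,x}&\dim R^0,\ \dim R^1,\ \dots\\
\hline
2&(1,1)&2&1,\ 2\\
2&(1,1,1,1)&4&1,\ 4,\ 6\\
3&(1,2)&4&1,\ 2,\ 3\\
3&(1,1,1)&6&1,\ 3,\ 6,\ 6\\
4&(2,2)&8&1,\ 2,\ 5,\ 6,\ 6\\
4&(1,1,1,1)&12&1,\ 4,\ 10,\ 20,\ 30,\ 36,\ 24
\end{array}
\]
\end{table}

\subsection{Period domains}
Let $\Omega_{\ud}\subset\prod_i\Gr(d_i,n)_\FF$ be the open set of tuples $(L_i)$ such that
\[
\sum_i\dim(L_i\cap W)\leq m\dim W
\]
for every subspace $W$ defined over $\FF_q$. This is a period domain over a finite field; see \cite{DOR}. Its complement is the union of the $\GL_n(\FF_q)$-translates of the unstable Schubert varieties of a rational flag. The Chow groups of such a Schubert variety are spanned by smaller Schubert varieties, which are again unstable. By the localization sequence, Theorem \ref{thm:main} gives a ring isomorphism
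\[
R^*(\Sht_{\ud,x})\cong\CH^*(\Omega_{\ud})_\QQ .
\]

\subsection{Complete subvarieties}\label{sec:complete}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
By Theorem \ref{thm:main} and \eqref{eq:degree}, it suffices to find a tautological divisor class that is ample on $Y$.

Choose an effective divisor $D$ on $X$ such that each $\cE_i(D)$ is globally generated, with no $H^1$, on all fibres over $Y$. Put $U_i=p_*\cE_i(D)$. We have $c_1(U_i)-c_1(U_{i-1})=c_1(\cS_i)$. The isomorphism $\psi$ and Theorem \ref{thm:flat} give $c_1(U_r)=q\,c_1(U_0)$ with rational coefficients. So each $c_1(U_i)$ is a tautological class, and it does not depend on $D$.

Choose a divisor $N$, away from the legs and $o$, such that no $\cE_i(D-N)$ has a nonzero section on any fibre. After a finite \'etale cover of $Y$, there is a level structure along $N$. It embeds each $U_i$ as a subbundle of a trivial bundle. Thus each $\det U_i^{-1}$ is globally generated.

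We claim that $\bigotimes_i\det U_i^{-1}$ is ample. If not, there is a smooth projective curve $C$, with a nonconstant map to $Y$, on which every $U_i$ has degree zero. A subbundle of degree zero in a trivial bundle is trivial. So $\cE_i(D)$ is a quotient of a trivial bundle on $X_C$, and it defines a map from $C$ to a Quot scheme. For large $D'$, Grothendieck's ample line bundle on the Quot scheme pulls back to $\det p_*\cE_i(D')$, which has degree zero. The map is therefore constant, and each $\cE_i$ is pulled back from $X_K$. Since $C$ is proper, the inclusions and $\psi$ are constant as well. This contradicts quasi-finiteness.

Finally, suppose that $\ud=(1^r)$ and that all the legs coincide. By Remark \ref{rmk:normalization}, we may replace $o$ by the common leg. The morphism \eqref{eq:flags} is quasi-finite, since two of its points give isomorphic shtukas only if they differ by an element of $\GL_n(\FF_q)$. Its source has dimension $m\binom n2=\frac12\dim\Sht_{(1^r),x}$.
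\end{proof}

\end{document}
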